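\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,text={150mm,240mm},centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bB}{\mathbb B}\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fS}{\mathfrak S}\newcommand{\fX}{\mathfrak X}
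\newcommand{\fY}{\mathfrak Y}\newcommand{\fp}{\mathfrak p}
\newcommand{\kb}{\bar k}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Arithmetic ball quotients and supersingular points]{A characterization of arithmetic ball quotients by their supersingular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ihara related the arithmeticity of a Fuchsian group to the supersingular points of the associated curve over $\bF_{p^2}$. We give a criterion of this kind for lattices in $PU(n,1)$, $n\geq 2$, cocompact or not. Suppose that the ball quotient has a model over $\bF_{p^{n+1}}$ carrying a versal one-dimensional $p$-divisible group. We prove that the lattice is arithmetic as soon as a proportion of about $p^{-(n-1)/2}$ of the supersingular points are rational with a given scalar Frobenius. Conversely, every arithmetic commensurability class has models in which all supersingular points have this property.
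\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
The theorems of Yau \cite{Yau77} and Simpson \cite{Sim88}, and their logarithmic version by Deng \cite{Den22}, recognize ball quotients by an equality of Chern classes. This equality holds for arithmetic and non-arithmetic lattices alike. We show that arithmeticity can be detected by counting points in the reduction at a single prime.

Fix an integer $n\geq2$ and a prime $p$, and put $q=p^{n+1}$. Let $X$ be a smooth $n$-dimensional variety over $\bF_q$, and let $G$ be a $p$-divisible group on $X$ of dimension one and height $n+1$. We call $G$ \emph{versal} if its Kodaira--Spencer map is an isomorphism. This is the counterpart in characteristic $p$ of a uniformizing variation of Hodge structures. In that case the set $\Sigma\subset X(\overline{\bF}_q)$ of \emph{supersingular} points, those where $G$ is connected, is finite. For $\varpi\in\bZ_p$ we put
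\[
N_\varpi:=\#\{x\in X(\bF_q)\mid \text{the Frobenius endomorphism of $G_x$ equals }\varpi\}.
\]
The points counted by $N_\varpi$ are supersingular.

A \emph{versal model} of a compact ball quotient is a smooth projective model over the Witt ring $\bZ_q=W(\bF_q)$ with ample canonical bundle, together with a versal $p$-divisible group. In the non-compact case we ask for a model of the Baily--Borel compactification, and for the group to be ordinary near the cusps (see Definition \ref{def:model}).

\begin{thmx}\label{main}
Let $\Gamma\subset PU(n,1)$ be a torsion free lattice, $n\geq 2$. Suppose that $\bB^n/\Gamma$ has a versal model at a prime $p$ whose special fiber satisfies
\begin{equation}\label{eq:main}
N_\varpi>\frac{p^{(n-1)/2}}{1+p+\cdots+p^{n-1}}\cdot\#\Sigma
\end{equation}
for some $\varpi\in\bZ_p$. Then $\Gamma$ is arithmetic.
\end{thmx}

There is no restriction on $p$, and no correspondence or family of abelian varieties is assumed to exist. The fraction in \eqref{eq:main} equals $1$ for $n=1$. For $n\geq2$ it is less than $p^{-(n-1)/2}$, so it tends to zero as either $p$ or $n$ grows. Thus in higher dimension a small part of the supersingular set already forces arithmeticity.

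The converse holds in a strong form. It is a consequence of the standard theory of unitary Shimura varieties, and we include the proof.

\begin{thmx}\label{main2}
Every arithmetic lattice in $PU(n,1)$, $n\geq2$, is commensurable with a torsion free lattice whose ball quotient has, at infinitely many primes $p$, a versal model with $N_\varpi=\#\Sigma>0$ for some $\varpi\in\bZ_p$.
\end{thmx}

Hence a commensurability class is arithmetic if and only if one of its members has a versal model satisfying \eqref{eq:main}. In the projective case the hypotheses can be placed entirely in characteristic $p$.

\begin{corx}\label{corx}
Let $X$ be a smooth, projective, geometrically connected variety of dimension $n\geq2$ over $\bF_{p^{n+1}}$, with $K_X$ ample. Let $G$ be a versal $p$-divisible group on $X$ of dimension one and height $n+1$. Then $X$ is the reduction of a compact ball quotient $\bB^n/\Gamma$, and
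\[
\#\Sigma=\chi(X,K_X)\prod_{i=1}^n(p^i-1).
\]
If \eqref{eq:main} holds for some $\varpi$, then $\Gamma$ is arithmetic.
\end{corx}

For instance, such a surface has $(p+1)(p-1)^2\chi(\cO_X)$ supersingular points, and it is arithmetic once $N_\varpi>\sqrt p\,(p-1)^2\chi(\cO_X)$.

Some condition on Frobenius is needed, because non-arithmetic lattices can have versal models (Remark \ref{rem:DM}). We do not know whether the constant in \eqref{eq:main} is optimal. We do not prove that every ball quotient has a versal model, and our criterion does not decide whether non-arithmetic lattices exist for $n\geq4$.

\subsection{Some history}
The basic test of arithmeticity is due to Margulis \cite{Mar91}: a lattice is arithmetic exactly when it has infinite index in its commensurator. For $PU(n,1)$, Bader--Fisher--Miller--Stover \cite{BFMS23} and Baldi--Ullmo \cite{BU23} proved that infinitely many maximal totally geodesic subvarieties force arithmeticity. The work of Esnault--Groechenig \cite{EG20} shows that rigid connections acquire Frobenius structures modulo almost all primes, whether or not the lattice is arithmetic.

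The model for Theorem \ref{main} is the work of Ihara on curves \cite{Iha79,Iha99}. A Shimura curve of genus $g$ over $\bF_{p^2}$ carries $(p-1)(g-1)$ special rational points. Ihara studied the converse by lifting to characteristic zero the union of the graph of Frobenius and its transpose, crossing at these points. Xia \cite{Xia13} showed that a proper curve with a versal $p$-divisible group of height two lifts canonically. Krishnamoorthy \cite{Kri22} combined this with a theorem of Mochizuki \cite{Moc98} to recognize Shimura curves modulo $p$, starting from a given \'etale correspondence without a core.

We borrow from these works the gluing of two Frobenius graphs, the canonical lifting, and the final appeal to the commensurator. The new point is that, for $n\geq2$, the two graphs lie on a surface \emph{in characteristic $p$}, where a partial gluing already produces a positive divisor. To exploit this we use the finiteness of formal function fields, as in Hartshorne \cite{Har68}. Formal neighborhoods of curves with some nodes pulled apart go back to Nori \cite{Nor83}; see also \cite{BC22}.

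\subsection{Main strategy}
We construct a Hecke correspondence at $p$. The height of the formal part of $G$ defines a surface $S$ and a projective curve $Z$, with $\Sigma\subset Z\subset S\subset X$.

\noindent{\bf Step 1.} We define a finite cover $S^\sharp\to S$ carrying a quotient $G^\sharp$ of $G$. Above $Z$ lie two curves, which cross over $\Sigma$. On each of them $G^\sharp$ is a Frobenius twist of $G$, and is therefore classified by a map to $X$. The two maps agree at the $N_\varpi$ points.

\noindent{\bf Step 2.} We pull the two curves apart at all the other crossings. By versality the classifying map extends to the resulting formal surface. Inequality \eqref{eq:main} says exactly that the intersection matrix of the two curves on this formal surface has a positive eigenvalue. The map is then algebraic, and we deduce that it exists on a finite \'etale cover of the original nodal curve.

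\noindent{\bf Step 3.} We lift this map to mixed characteristic. Since $Z$ is cut out by ample divisors, the lift is algebraic. By purity and the Schwarz lemma it is an \'etale correspondence between ball quotients.

\noindent{\bf Step 4.} We exhibit an infinite orbit of this correspondence and apply the theorem of Margulis.

\section{Versal $p$-divisible groups and versal models}

Write $\kb=\overline{\bF}_p$ and $\bQ_q=\bZ_q[1/p]$. Morphisms between schemes over $\bF_q$, $\bZ_q$ or $\bQ_q$ are only required to be linear over $\bF_p$, $\bZ_p$ or $\bQ_p$. Degrees on curves are taken over $\bF_q$. We denote by $\Fr$ the absolute Frobenius of a scheme. For a $p$-divisible group $G$ in characteristic $p$ we put $G^{(p^i)}=(\Fr^i)^*G$, and $F:G\to G^{(p)}$ is the Frobenius isogeny.

We use two elementary facts about a one-dimensional $G$. The isogeny $F$ has degree $p$, and a homomorphism with source $G$ factors through $F$ if and only if its differential vanishes. Over $\kb$, every finite subgroup of $G$ is the product of some $\ker F^i$ and an \'etale group, so there are finitely many of each order.

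\subsection{Versal $p$-divisible groups}
Let $\widehat\cX$ be a smooth $p$-adic formal scheme of relative dimension $n$ over $\bZ_q$, with special fiber $X$. Let $\cG$ be a $p$-divisible group on $\widehat\cX$ of dimension one and height $n+1$, and put $G=\cG|_X$. Its Dieudonn\'e crystal gives a vector bundle $\bD$ of rank $n+1$ with a connection. The line bundle $\omega$ of invariant differentials of $\cG$ is a subbundle of $\bD$.

\begin{dfn}
The group $\cG$, or $G$, is \emph{versal} if the Kodaira--Spencer map from the tangent bundle to $\Hom(\omega,\bD/\omega)$ is an isomorphism.
\end{dfn}

Assume from now on that this holds. Then
\begin{equation}\label{eq:K}
K_{\widehat\cX}\simeq\omega^{n+1}\otimes(\det\bD)^{-1}.
\end{equation}
On $X$, the Hodge and conjugate filtrations give $(\det\bD)^p\simeq\det\bD$. Hence $K_X^{p-1}$ is a positive power of $\omega$.

\begin{lem}\label{lem:lift}
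Let $U_0\subset U$ be a closed subscheme defined by a nilpotent ideal, with $p$ nilpotent on $U$. Let $G'$ be a $p$-divisible group on $U$. Every pair $(f_0,\iota_0)$, consisting of a morphism $f_0:U_0\to\widehat\cX$ and an isomorphism $\iota_0:f_0^*\cG\simeq G'|_{U_0}$, extends uniquely to such a pair on $U$.
\end{lem}

\begin{proof}
We may assume that $U$ is affine and that the ideal $I$ has square zero. The lifts of $f_0$ form a torsor under $f_0^*T_{\widehat\cX}\otimes I$. By Grothendieck--Messing theory \cite{Mes72,Ill85}, the lifts of $f_0^*\cG$ form a torsor under $f_0^*\Hom(\omega,\bD/\omega)\otimes I$. These lifts have no non-trivial automorphism reducing to the identity. The map $f\mapsto f^*\cG$ between the two torsors is equivariant for the Kodaira--Spencer isomorphism, so it is bijective.
\end{proof}

We call such a pair $(f,\iota)$ a \emph{classifying pair} for $G'$. Passing to the limit, a classifying pair on the reduced subscheme of a noetherian formal scheme over $\Spf\bZ_p$ extends uniquely to the formal scheme.

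\subsection{The height stratification}
Let $X_i\subset X$ be the closed subscheme on which multiplication by $p$ factors through $F^{i+1}$. Thus $X_0=X$. On $X_{i-1}$ we write
\[
p=V_i\circ F^i,\qquad V_i:G^{(p^i)}\to G.
\]
The differential of $V_i$ is a section $v_i\in H^0(X_{i-1},\omega^{p^i-1})$, and $X_i$ is its zero scheme. The subscheme $X_1$ is the \emph{non-ordinary locus}.

Let $x$ be a $\kb$-point at which the formal part of $G$ has height $h$. By Lemma \ref{lem:lift}, the completed local ring at $x$ is the universal deformation ring of $G_x$ in characteristic $p$. This is a power series ring over the Lubin--Tate ring of the formal part, whose coordinates can be taken to be lifts of $v_1,\dots,v_{h-1}$; see \cite{LT66} and \cite[Chapter II]{HT01}. Hence $X_i$ is smooth of pure dimension $n-i$, or empty. We put
\[
S:=X_{n-2},\qquad Z:=X_{n-1}.
\]
The section $v_n$ on the curve $Z$ has simple zeros, and these are the supersingular points.

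\subsection{Versal models and the Lefschetz property}

\begin{dfn}\label{def:model}
A \emph{versal model} at $p$ consists of the following data.
\begin{enumerate}
\item A flat projective $\bZ_q$-scheme $\cX^*$ whose fibers are geometrically normal, geometrically connected and of dimension $n$.
\item A smooth open subscheme $\cX\subset\cX^*$ whose complement is finite over $\bZ_q$ (possibly empty), such that a positive power of $K_{\cX/\bZ_q}$ extends to an ample line bundle $L$ on $\cX^*$.
\item A versal $p$-divisible group $\cG$ of dimension one and height $n+1$ on the $p$-adic completion $\widehat\cX$ of $\cX$, whose non-ordinary locus $X_1$ is closed in $\cX^*$.
\end{enumerate}
It is a versal model \emph{of $\bB^n/\Gamma$} if $\cX\otimes\bC$ is isomorphic to the algebraic variety $\bB^n/\Gamma$ for some embedding $\bQ_q\subset\bC$.
\end{dfn}

Fix a versal model. Denote its special fibers by $X\subset X^*$ and its generic fibers by $X_\eta\subset X_\eta^*$. Replacing $L$ by a power, we assume that $L$ is very ample and that $L|_X\simeq\omega^e$ for some $e>0$. Let $\fX$ be the completion of $\cX$ along $Z$. The \emph{tube} is the set of closed points of $X_\eta^*$ which specialize into $Z$. It is contained in $X_\eta$.

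\begin{lem}\label{lem:lef}
\begin{enumerate}
\item For every $m$, the map $H^0(\cX^*,L^m)\to H^0(\fX,L^m)$ is bijective. The curve $Z$ is non-empty, projective and irreducible.
\item Every prime divisor of $X^*_\eta$ meets the tube.
\end{enumerate}
\end{lem}

\begin{proof}
By normality, $v_1^e$ extends to a section of $L^{p-1}$ on $X^*$. Its zero set has no isolated points, so it is the closure of $X_1$, which is $X_1$. By ampleness, suitable powers of $v_1,\dots,v_{n-1}$ lift to sections $s_1,\dots,s_{n-1}$ of one power of $L$ on $\cX^*$. Their common zero set in $X^*$ is $Z$, which is therefore non-empty and projective. On any prime divisor of $X_\eta^*$ these $n-1$ sections have a common zero, and this zero specializes into $Z$. This proves (2).

After raising the $s_i$ to a power, we can add two sections $s_0,s_n$ with no common zero on $Z$. We obtain a finite morphism $\cX^*\to\bP^n_{\bZ_q}$, under which $Z$ is the set-theoretic preimage of a line $\Lambda$ in the special fiber. The direct image $\cF$ of $L^m$ is reflexive, so there is an exact sequence $0\to\cF\to\cF_0\to\cF_1$ in which the $\cF_i$ are sums of line bundles. It thus suffices to show that $\cO(j)$ has the same sections on $\bP^n_{\bZ_q}$ as on its completion along $\Lambda$.

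Work modulo $p^r$, and filter by powers of the ideal $(s_1,\dots,s_{n-1})$. The $k$-th graded piece is a sum of copies of $\cO_{\bP^1}(j-k)$. All its sections come from polynomials, and it has none for $k>j$. This proves the bijectivity. The case $m=0$ shows that the smooth curve $Z$ is connected.
\end{proof}

Put $d:=\deg(\omega|_Z)>0$. Counting the zeros of $v_n$ gives $\#\Sigma=(p^n-1)d$. Hence \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:main2}
N_\varpi^2>(p-1)^2\,p^{n-1}d^2.
\end{equation}

\section{A Hecke correspondence in characteristic $p$}\label{sec:charp}

In this section we fix a versal model satisfying \eqref{eq:main2}. The goal is Proposition \ref{prop:charp}.

\subsection{A surface and two curves}
The following construction imitates the modular curve of level $\Gamma_0(p)$; compare \cite[Chapter 13]{KM85}. On $S$, the isogeny $V_{n-1}:G^{(p^{n-1})}\to G$ has degree $p^2$, and it is \'etale outside $Z$. Let $S^\sharp\to S$ be the scheme of finite locally free subgroups $H\subset\ker V_{n-1}$ of order $p$. It is projective over $S$ with finite fibers, hence finite, and it is \'etale over $S-Z$.

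We keep the names $G$ and $\omega$ for the pull-backs to $S^\sharp$. Put $G^\sharp:=G^{(p^{n-1})}/H$, and let $\omega^\sharp$ be its bundle of invariant differentials. Then $V_{n-1}$ is the composite of two isogenies of degree $p$,
\[
G^{(p^{n-1})}\xrightarrow{\ \phi\ }G^\sharp\xrightarrow{\ \psi\ }G .
\]
Their differentials are maps
\[
a:\omega^\sharp\to\omega^{p^{n-1}},\qquad b:\omega\to\omega^\sharp,\qquad ab=v_{n-1}.
\]
Let $Z_a$ and $Z_b$ be the zero schemes of $a$ and $b$, and put $Y:=Z_a\cup Z_b$.

\begin{lem}\label{lem:curves}
There are isomorphisms
\begin{align*}
j_a:Z&\to Z_a,& z&\mapsto(z,\ \ker F),\\
j_b:Z&\to Z_b,& w&\mapsto\big(\Fr(w),\ \ker(V_n:G_w^{(p^n)}\to G_w)\big).
\end{align*}
The scheme $S^\sharp$ is a smooth surface. The curves $Z_a$ and $Z_b$ meet transversally, exactly at the points above $\Sigma$, and
\begin{equation}\label{eq:self}
Z_a^2=-(p-1)p^{n-1}d,\qquad Z_b^2=-(p-1)d.
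\end{equation}
\end{lem}

\begin{proof}
The equation $a=0$ means that $H=\ker F$. The subgroup $\ker F$ lies in $\ker V_{n-1}$ precisely over $Z$. Hence $j_a$ is an isomorphism. Along $j_a$ we have $G^\sharp=G^{(p^n)}$, $\phi=F$ and $\psi=V_n$. In particular $j_a^*b=v_n$.

For a point $w$ of $Z$, the isogeny $V_{n-1}$ of $G_w^{(p)}$ equals $F\circ V_n$. So $j_b$ is well defined, and along it we have $G^\sharp=G_w$, $\phi=V_n$ and $\psi=F$. Above a non-supersingular $\kb$-point of $Z$ we have $\ker V_{n-1}=\ker F\times\bZ/p$. The first factor gives a point with $a=0\neq b$, and the second a point with $a\neq0=b$. Above a supersingular point there is a single point, at which $a=b=0$. Thus $j_b$ is bijective on $\kb$-points.

Let $R$ be an artinian local ring with residue field $\kb$, and let $(x,H)\in Z_b(R)$ lift $j_b(w_0)$. By Lemma \ref{lem:lift}, there is a unique lift $w\in X(R)$ of $w_0$ with $G^\sharp_R=G_w$ as deformations of $G_{w_0}$. Since $b=0$, we have $\psi=u\circ F$ for an isomorphism $u:G_w^{(p)}\to G_x$ reducing to the identity. Uniqueness in Lemma \ref{lem:lift} gives $x=\Fr(w)$ and $u=1$. From $\psi\phi F^{n-1}=p$ we get $p=\phi F^{n-1}\psi=\phi F^n$ on $G_w$. Therefore $w\in Z(R)$ and $\phi=V_n$, so $w$ is the unique lift of $w_0$ mapping to $(x,H)$. This shows that $j_b$ is \'etale, and hence an isomorphism.

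Next take a strictly henselian trait in $S$ whose generic point is outside $Z$ and whose closed point is a given non-supersingular point of $Z$. After a finite extension, the generic fiber of $\ker V_{n-1}$ is $(\bZ/p)^2$. The closure of one of its $p+1$ lines is the connected component of $\ker V_{n-1}$, and the closures of the others are \'etale. So both $Z_a$ and $Z_b$ lie in the closure of $S^\sharp-Y$. At a closed point of $Y$, the local ring of $S^\sharp$ therefore has dimension two. Its quotient by $a$ or by $b$ is regular of dimension one, so it is regular.

Transversality follows from $j_a^*b=v_n$. Finally, $\cO(Z_a)=\omega^{p^{n-1}}\otimes(\omega^\sharp)^{-1}$ pulls back under $j_a$ to $\omega^{p^{n-1}-p^n}|_Z$. Likewise $\cO(Z_b)=\omega^\sharp\otimes\omega^{-1}$ pulls back under $j_b$ to $\omega^{1-p}|_Z$. This gives \eqref{eq:self}.
\end{proof}

\subsection{A formal surface}
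Since $N_\varpi>0$, comparing degrees of isogenies shows that $\varpi=cp$ with $c\in\bZ_p^\times$. We define a classifying pair $(f,\iota)$ for $G^\sharp$ on each of the two curves:
\begin{itemize}
\item on $Z_a$, put $f(j_a(z))=\Fr^n(z)$, and define $\iota$ by $\iota\circ F=\phi$;
\item on $Z_b$, put $f(j_b(w))=w$, and define $\iota$ by $\iota\circ cV_n=\phi$.
\end{itemize}
Call a node of $Y$ \emph{good} if it lies above one of the $N_\varpi$ points, and \emph{bad} otherwise.

The two pairs agree at each good node $j_a(z)=j_b(w)$. Indeed, $z=\Fr(w)$ and $w$ is $\bF_q$-rational, so $\Fr^n(z)=\Fr^{n+1}(w)=w$. On $G_w$ we have $F\circ F^n=\varpi=cV_n\circ F^n$, and hence $F=cV_n$.

We now separate the two curves at the bad nodes. Consider the completions of $S^\sharp$ along the three locally closed subsets
\[
Y-\{\text{bad nodes}\},\qquad Z_a-\{\text{good nodes}\},\qquad Z_b-\{\text{good nodes}\}.
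\]
Glue the second to the first over $Z_a-Z_b$, and the third to the first over $Z_b-Z_a$. The result is a connected regular formal surface $\fS$, with a morphism to $S^\sharp$. Its reduced subscheme is the union of two Cartier divisors $D_a\simeq Z_a$ and $D_b\simeq Z_b$, which cross transversally at the good nodes only. Their normal bundles are unchanged, so
\begin{equation}\label{eq:matrix}
D_a^2=-(p-1)p^{n-1}d,\qquad D_b^2=-(p-1)d,\qquad D_a\cdot D_b=N_\varpi.
\end{equation}
The two classifying pairs glue on the nodal curve $D_a\cup D_b$. By Lemma \ref{lem:lift} they extend to a classifying pair
\begin{equation}\label{eq:pair}
f:\fS\to X,\qquad \iota:f^*G\simeq G^\sharp|_\fS .
\end{equation}

Since $\fS$ is connected and regular, the graded ring $\bigoplus_{m\geq0}H^0(\fS,\omega^m)$ is a domain. Let $k(\fS)$ be the field of quotients of two of its elements of the same degree.

\begin{lem}\label{lem:G2}
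The field $k(\fS)$ is a finite extension of the function field $k(S_0)$ of the component $S_0$ of $S$ containing $Z$.
\end{lem}

\begin{proof}
By \eqref{eq:matrix}, inequality \eqref{eq:main2} reads $(D_a\cdot D_b)^2>D_a^2\,D_b^2$. So there are positive integers $\mu,\nu$ such that $D:=\mu D_a+\nu D_b$ has positive degree on both $D_a$ and $D_b$.

Filter $H^0(\fS,\omega^m)$ by the order of vanishing along $D$. The filtration is separated, and its $k$-th graded piece embeds in $H^0(D,\omega^m(-kD))$. The sheaf $\omega^m(-kD)|_D$ is a successive extension of $\mu+\nu$ line bundles on $D_a$ or $D_b$. Each has degree at most $C(m+1)-k$, with $C$ independent of $m$ and $k$. Summing over $k$ gives
\[
\dim H^0(\fS,\omega^m)\leq C'(m+1)^2 .
\]

Take $r$ elements of $k(\fS)$ which are linearly independent over $k(S_0)$. Write them over a common denominator, with numerators of degree $m_0$. Multiplying the numerators by sections of $L^m$ on the closure $S_0^*\subset X^*$ of $S_0$, we get
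\[
r\cdot h^0(S_0^*,L^m)\leq C'(em+m_0+1)^2 .
\]
Letting $m\to\infty$ bounds $r$ independently of $m_0$.
\end{proof}

\subsection{Algebraization}
We use de Jong's extension theorem \cite[Corollary 1.2]{dJ98}: over a discrete valuation ring of characteristic $p$, every homomorphism between the generic fibers of two $p$-divisible groups extends uniquely. The same then holds over any normal integral noetherian $\bF_p$-scheme, since maps of vector bundles on such a scheme extend across codimension two.

\begin{proposition}\label{prop:charp}
There is a finite \'etale surjection $Y'\to Y$ such that $G^\sharp|_{Y'}$ admits a classifying pair.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $I$ be the scheme over $S^\sharp\times_{\bF_p}X$ of isomorphisms $\mathrm{pr}_2^*G\simeq\mathrm{pr}_1^*G^\sharp$. It is the inverse limit of the relatively affine schemes of isomorphisms of the $p^r$-torsion. Choose an affine open subset $\Spf B\subset\fS$ which is contained in $D_a-D_b$ and non-empty. The pair \eqref{eq:pair} gives a morphism $\Spec B\to I$. Let $M\subset\Frac B$ be the residue field of the image of the generic point. We claim that $M$ is finite over $k(S_0)$.

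Let $\cA_r$ and $\cA_r^\sharp$ be the vector bundles of functions on $G[p^r]$ over $X$ and on $G^\sharp[p^r]$ over $S^\sharp$. Over the function field of the component of $S^\sharp$ containing $Y$, the field $M$ is generated by the coordinates of $f$ and by the matrix entries of the isomorphisms $f^*\cA_r\simeq\cA_r^\sharp$.

The coordinates of $f$ are quotients of sections of $f^*L\simeq(\omega^\sharp)^e$. For large $m$, the bundle $\cA_r\otimes L^m$ is globally generated on $X$, and $(\cA_r^\sharp)^\vee\otimes\omega^{em}$ is globally generated on $S^\sharp$. In bases taken from such sections, the matrix entries are quotients of global sections on $\fS$ of line bundles $(\omega^\sharp)^i\otimes\omega^j$ with $i,j\geq0$. Multiplying numerators and denominators by $a^i$, we see that all these generators lie in $k(\fS)$. The claim now follows from Lemma \ref{lem:G2}.

\textbf{Step 2.} Let $P$ be the normalization in $M$ of the closure of the image of $\Spec M$ in $S^\sharp\times_{\bF_p}X^*$. It is a normal surface, with a proper morphism $\rho:P\to S^\sharp$ and a morphism $f:P\to X^*$. Put $U:=f^{-1}(X)$. By de Jong's theorem, the isomorphism $\iota:f^*G\simeq\rho^*G^\sharp$ extends from the generic point to $U$.

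Put $Y':=f^{-1}(Z)$, with its reduced structure. It is closed in $P$ and contained in $U$. The height of the formal part is an isogeny invariant, so $Y'=\rho^{-1}(Y)\cap U$ as sets. Thus $Y'$ is open and closed in $\rho^{-1}(Y)$, and in particular proper over $Y$. It is also non-empty: the discrete valuation of $\Frac B$ defined by $D_a$ has a center on $P$, and $f$ maps this center into $Z$.

The morphism $\rho$ is quasi-finite along $Y'$. Otherwise $Y'$ would contain a complete curve contracted by $\rho$. The map $f$ would be non-constant on that curve, while $f^*\omega\simeq\rho^*\omega^\sharp$ would be trivial on it. This contradicts the ampleness of $\omega$.

\textbf{Step 3.} Let $t$ be a $\kb$-point of $Y'$. Let $\cO\subset\cO_t$ be the completed strict local rings of $S^\sharp$ at $\rho(t)$ and of $P$ at $t$. This is a finite extension of normal domains with the same residue field, and $\Frac\cO_t$ is generated by $M$ and $\Frac\cO$.

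By Lemma \ref{lem:lift}, the value of $(f,\iota)$ at $t$ extends to a classifying pair for $G^\sharp$ over $\cO$. By uniqueness, its pull-back to $\cO_t$ is $(f,\iota)$. In other words, the morphism $\Spec\cO_t\to I$ factors through $\Spec\cO$. The definition of $M$ then gives $M\subset\Frac\cO$, and hence $\cO_t=\cO$.

So $\rho$ is \'etale along $Y'$, and $Y'\to Y$ is finite \'etale. It is surjective because $Y$ is connected.
\end{proof}

\section{Arithmeticity of ball quotients with many rational supersingular points}

We keep the assumptions of Section \ref{sec:charp}, and suppose that the versal model is a model of $\bB^n/\Gamma$.

\subsection{Lifting to characteristic zero}
Let $\fY\to\fX$ be the formal scheme of finite locally free subgroups $H\subset\cG[p]$ of order $p^n$. It is finite over $\fX$, and \'etale after inverting $p$.

Taking the preimage of a subgroup under $F^{n-1}$ embeds $Y$ in $\fY$ as a closed subscheme. At a $\kb$-point of $Z$, every subgroup of $G[p]$ of order $p^n$ contains $\ker F^{n-1}$. Hence $Y$ is the reduced subscheme of $\fY$, and $\cG/H$ restricts to $G^\sharp$ on it.

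The cover of Proposition \ref{prop:charp} lifts to a finite \'etale surjection $\fY'\to\fY$. Let $\pi_1:\fY'\to\fX$ be the projection. Lemma \ref{lem:lift} gives a morphism
\[
\pi_2:\fY'\to\widehat\cX\qquad\text{with}\qquad\pi_2^*\cG\simeq(\pi_1^*\cG)/H .
\]
The isogeny $\pi_1^*\cG\to\pi_2^*\cG$ induces maps on $\omega$ and on $\bD$ which become invertible after inverting $p$. By \eqref{eq:K}, we obtain a map
\[
\alpha:\pi_2^*L\to\pi_1^*L
\]
with the same property.

By a \emph{rigid point} of $\fY'$ we mean a point with values in the ring of integers of a finite extension of $\bQ_p$. Its images under $\pi_1$ and $\pi_2$ are points of $X_\eta$.

\begin{proposition}\label{prop:alg}
There exist a normal scheme $T$ of pure dimension $n$, a finite morphism $g_1:T\to X_\eta^*$, an open subset $T^\circ\subset g_1^{-1}(X_\eta)$ and a morphism $g_2:T^\circ\to X_\eta$ with the following properties.
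\begin{enumerate}
\item The morphism $g_1$ is \'etale over $X_\eta$.
\item The complement of $T^\circ$ has codimension at least two, and $g_2^*L\simeq g_1^*L$ on $T^\circ$.
\item For every rigid point $y$ of $\fY'$, there is a point $t$ of $T^\circ$ with $g_i(t)=\pi_i(y)$ for $i=1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Put
\[
R:=\bigoplus_{m\geq0}H^0(X^*_\eta,L^m),\qquad R':=\bigoplus_{m\geq0}H^0(\fY',\pi_1^*L^m)[1/p].
\]
Let $\Spf A_0\subset\fX$ be a non-empty affine open subset obtained by completing an affine open subset of $\cX$ on which $L$ is trivial. Let $\Spf A_0'$ be its preimage in $\fY'$, and put $A=A_0[1/p]$ and $A'=A_0'[1/p]$. The ring $A_0$ is a regular domain. The algebra $A'$ is finite \'etale over $A$, of a degree $\delta$ independent of the chart. In particular $R'$ is reduced, and torsion free over $R$.

Let $s\in H^0(\fY',\pi_1^*L^m)$. The coefficients of the characteristic polynomial of $s$ on $A'$ are integral over $A_0$, so they belong to $A_0$. They glue to sections of powers of $L$ on $\fX$. By Lemma \ref{lem:lef}(1), they lie in $R$. Thus every homogeneous element of $R'$ satisfies a monic equation of degree $\delta$ over $R$.

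Let $Q$ be the function field of $X_\eta$. Let $Q'$ be the degree zero part of the localization of $R'$ at the non-zero homogeneous elements of $R$. It is a reduced $Q$-algebra in which every element has degree at most $\delta$. Since $Q$ has characteristic zero, $Q'$ is a finite \'etale $Q$-algebra.

We define $T$ to be the normalization of $X_\eta^*$ in $Q'$. By integrality, the elements of $R'$ of degree $m$ are sections of $g_1^*L^m$ on $T$.

\textbf{Step 2.} We show that the natural map
\begin{equation}\label{eq:inj}
Q'\otimes_Q\Frac A\longrightarrow A'\otimes_A\Frac A
\end{equation}
is injective. Let $u$ generate $Q'$ over $Q$. By Step 1, the characteristic polynomial of $u$ on the right hand side has coefficients in $Q$ and annihilates $u$ in $Q'$. It is therefore divisible by the minimal polynomial of $u$. So every root of the minimal polynomial is a value of $u$ at a geometric point of the right hand side. This gives the injectivity.

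Let $T_A$ be the base change of $T$ along $\Spec A\to X_\eta$. This morphism is regular by excellence, so $T_A$ is normal. By \eqref{eq:inj}, the ring $\cO(T_A)$ is a normal intermediate ring of the finite \'etale extension $A\subset A'$. Consequently $T_A$ is \'etale over $A$, and $\Spec A'\to T_A$ is surjective.

Every point of the tube comes from some chart. It follows that $g_1$ is \'etale above the tube, and that the points of $T$ above the tube are exactly the images of the rigid points of $\fY'$. By purity, the branch locus of $g_1$ in $X_\eta$ is a divisor. By Lemma \ref{lem:lef}(2) it is empty. This proves (1).

\textbf{Step 3.} The formula $s\mapsto\alpha^{\otimes m}(\pi_2^*s)$ defines a second homomorphism of graded rings $R\to R'$. Outside the common zeros of the images of the sections of $L$, it defines a morphism $g_2$ from $T$ to $X^*_\eta$, with $g_2^*L\simeq g_1^*L$. Let $T^\circ$ be the open subset of that locus where both $g_1$ and $g_2$ take values in $X_\eta$.

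The map $\alpha$ is invertible after inverting $p$. So the image $t\in T$ of a rigid point $y$ lies in $T^\circ$, and $g_2(t)=\pi_2(y)$. This proves (3). By Step 2, $T^\circ$ contains every point above the tube. By Lemma \ref{lem:lef}(2), it therefore meets every prime divisor of $T$. This proves (2).
\end{proof}

\subsection{The correspondence over $\bC$}
Extend the given embedding $\bQ_q\subset\bC$ to $\overline\bQ_p$. Then $X_\eta\otimes_{\bQ_p}\bC$ is the disjoint union of $n+1$ varieties, each conjugate to $\bB^n/\Gamma$ under an automorphism of $\bC$. Any such conjugate is again the quotient of $\bB^n$ by a torsion free lattice. This is due to Kazhdan, Mok--Yeung and Baldi--Ullmo; see \cite[Corollary C]{Den22}. So we can write
\[
X_\eta\otimes_{\bQ_p}\bC=\coprod_{i=0}^n\bB^n/\Gamma_i,\qquad\Gamma_0=\Gamma .
\]

\begin{lem}\label{lem:schwarz}
Let $\Omega$ be a connected component of $T^\circ\otimes_{\bQ_p}\bC$, mapped by $g_1$ to $\bB^n/\Gamma_i$ and by $g_2$ to $\bB^n/\Gamma_j$. Then there are a subgroup $\Gamma'\subset\Gamma_i$ of finite index and an element $\gamma\in PU(n,1)$ with $\gamma\Gamma'\gamma^{-1}\subset\Gamma_j$, such that $\Omega$ is open in $\bB^n/\Gamma'$, and $g_1$ and $g_2$ are induced by the identity and by $\gamma$.
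\end{lem}

\begin{proof}
By Proposition \ref{prop:alg}, $\Omega$ is the complement of a subvariety of codimension at least two in a finite \'etale cover $\bB^n/\Gamma'$ of $\bB^n/\Gamma_i$. The preimage of $\Omega$ in $\bB^n$ is simply connected, so $g_2$ lifts to a map from this preimage to $\bB^n$. By Hartogs' theorem and the maximum principle, the lift extends to a holomorphic map $\gamma:\bB^n\to\bB^n$.

Let $\kappa$ be the invariant K\"ahler form on $\bB^n$ which represents $c_1(K)$ on each quotient. The Schwarz--Pick lemma gives $\gamma^*\kappa\leq\kappa$. On the other hand, $L$ is a power of the canonical bundle and $g_2^*L\simeq g_1^*L$. Hence $\int_C(\kappa-\gamma^*\kappa)=0$ for every complete curve $C\subset\Omega$.

Since $T$ is projective and $T-T^\circ$ has codimension at least two, every tangent vector of $\Omega$ is tangent to such a curve. So $\gamma^*\kappa=\kappa$, and $\gamma\in PU(n,1)$. The inclusion $\gamma\Gamma'\gamma^{-1}\subset\Gamma_j$ holds because $\gamma$ lifts $g_2$.
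\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $W=W(\kb)$, and let $W^{\rm nr}\subset W$ be the union of the Witt rings of the finite fields. Consider a point $x\in\cX(W)$ which reduces to a non-supersingular point of $Z$. Then $\cG_x$ is an extension
\[
0\to\cG_x^0\to\cG_x\to\bQ_p/\bZ_p\to0,
\]
where $\cG^0_x$ is a one-dimensional formal group of height $n$. Over each ring $W/p^r$, such extensions are classified functorially by the points of this formal group \cite[Appendix]{Mes72}. We thus get a class $\xi\in\cG_x^0(pW)$.

Let $\ell(x)$ be the valuation of a coordinate of $\xi$. It is the supremum of those $r$ for which the extension splits modulo $p^r$, so it depends only on the isomorphism class of $\cG_x$. The quotient $\cG_x/\cG_x^0[p]$ is the push-out of the extension along multiplication by $p$ on $\cG^0_x$, and has class $[p](\xi)$. If $2\leq\ell(x)<\infty$, this class has valuation $\ell(x)+1$.

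By Lemma \ref{lem:lift}, every deformation of the special fiber of $\cG_x$ occurs at some point of $\cX(W)$. So there is a $\bZ_q$-linear point with $\ell=2$. Approximating it modulo $p^3$, we find a $\bZ_q$-linear point $x_0\in\cX(W^{\rm nr})$ with $\ell(x_0)=2$.

We define $x_r\in\cX(W^{\rm nr})$ inductively. The subgroup $\cG^0_{x_r}[p]$ has order $p^n$, so it gives a point of $\fY$ above $x_r$. Lift this point to a point $y_r\in\fY'$ with values in a finite unramified extension of $\bZ_p$, and put $x_{r+1}:=\pi_2(y_r)$. Then
\[
\cG_{x_{r+1}}\simeq\cG_{x_r}/\cG^0_{x_r}[p].
\]
In particular $x_{r+1}$ again reduces to a non-supersingular point of $Z$, and $\ell(x_r)=r+2$ for all $r$. So the points $x_r$ are pairwise distinct.

View the $x_r$ as points of $\coprod_i\bB^n/\Gamma_i$, with $x_0\in\bB^n/\Gamma$. By Proposition \ref{prop:alg}(3), each $x_r$ is related to $x_{r+1}$ by one of the correspondences of Lemma \ref{lem:schwarz}. Infinitely many of the $x_r$ lie in a single component $\bB^n/\Gamma_i$. Composing correspondences, we see that $\Gamma_i$ is commensurable with a conjugate of $\Gamma$, and that these infinitely many points lie in the image of one orbit of the commensurator of $\Gamma_i$.

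Therefore $\Gamma_i$ has infinite index in its commensurator. By the theorem of Margulis \cite[Chapter IX, Theorem B]{Mar91}, it is arithmetic. Hence so is $\Gamma$. \qed

\begin{rem}\label{rem:DM}
Take a cocompact non-arithmetic lattice of Deligne--Mostow \cite{DM86}. On a finite cover of its ball quotient, the uniformizing variation of Hodge structures is an eigenspace in the first cohomology of an abelian scheme with an action of a cyclotomic ring. Spread out, and choose a suitable large prime which splits completely in that ring. The corresponding factor of the $p$-divisible group is then versal, of dimension one and height $n+1$. So versal models exist for these lattices, and Theorem \ref{main} gives an upper bound for all their numbers $N_\varpi$.
\end{rem}

\section{Construction of versal models}

\subsection{Proof of Theorem \ref{main2}}
An arithmetic lattice in $PU(n,1)$ comes from the unitary group of a hermitian module over a central simple algebra $B$ with involution, whose center is a CM field $E$. The signature is $(n,1)$ at one archimedean place and definite at the others.

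We use the associated moduli scheme $\mathcal M$ of polarized abelian varieties $A$ with an action of a maximal order of $B$ and a principal level $N$ structure \cite[\S5]{Kot92}. For $N$ large it is a fine moduli scheme, smooth at almost all primes, and its reflex field lies in the Galois closure $\widetilde E$ of $E$. One of its geometric components is $\bB^n/\Gamma$, with $\Gamma$ torsion free and commensurable with the given lattice.

Let $p$ be a large prime which splits completely in the ray class field of $\widetilde E$ modulo $N$, and in a field of definition of this component. There are infinitely many such primes. Let $\cX$ be the corresponding component of $\mathcal M$ over $\bZ_q$. Since $p$ is large, spreading out the Baily--Borel compactification \cite{BB66} gives a scheme $\cX^*$ satisfying (1) and (2) of Definition \ref{def:model}.

By Morita equivalence, for each prime $\fp\mid p$ of $E$, the group $A[\fp^\infty]$ is a power of a $p$-divisible group $\cG_\fp$ of height $n+1$. Let $m_\fp$ be its dimension. The polarization makes $\cG_\fp$ and $\cG_{\bar\fp}$ dual, so $m_\fp+m_{\bar\fp}=n+1$. The signature condition gives one prime $\fp_1$ with $m_{\fp_1}=1$. For $\fp\neq\fp_1,\bar\fp_1$, the group $\cG_\fp$ is \'etale or multiplicative, and has no non-trivial deformations. By the Serre--Tate theorem, $\cG:=\cG_{\fp_1}$ is versal.

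We check that the non-ordinary locus is proper. Consider a point of it over the fraction field of a complete discrete valuation ring of characteristic $p$. After a finite extension, $A$ has semistable reduction. If the toric part were non-zero, its rational character group would be a non-zero $E$-vector space. Every $\cG_\fp$ would then contain a non-zero multiplicative subgroup, and $\cG$ would be ordinary. So $A$ has good reduction, and the additional structures extend. Thus we have a versal model.

It remains to compute Frobenius. Choose a prime $\mathfrak P\mid p$ of $\widetilde E$. By the choice of $p$, it has a generator $\beta\equiv1\pmod N$. For $\fp\mid p$, choose $\tau\in\mathrm{Gal}(\widetilde E/\bQ)$ with $\tau\mathfrak P\mid\fp$, and put $\beta_\fp:=N_{\widetilde E/E}(\tau\beta)$. This element is independent of the choice of $\tau$ and generates $\fp$. Moreover $\overline{\beta_\fp}=\beta_{\bar\fp}$ and $\prod_\fp\beta_\fp=p$. Put
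\[
\pi:=\prod_{\fp\mid p}\beta_\fp^{m_\fp},\qquad\text{so that}\qquad \pi\bar\pi=q,\qquad\pi\equiv1\pmod N .
\]

Let $x\in X(\kb)$ be supersingular. On $\cG_{\fp,x}$, the kernel of $F^{n+1}$ is the $p^{m_\fp}$-torsion. This is clear for $\fp_1$ and for the \'etale and multiplicative factors, and it follows by duality for $\bar\fp_1$. Hence $F^{n+1}=u\circ\pi$ for an isomorphism $u:A_x\to A_x^{(q)}$.

The map $u$ commutes with the action of the order. It respects the polarizations because $\pi\bar\pi=q$, and the level structures because $\pi\equiv1\pmod N$. So $x$ is $\bF_q$-rational. The objects of $\mathcal M$ have no non-trivial automorphisms, so $u$ is the descent datum of $A_x$, and the Frobenius endomorphism of $A_x$ is $\pi$.

Let $\varpi$ be the image of $\pi$ in $E_{\fp_1}=\bQ_p$. Then $N_\varpi=\#\Sigma=(p^n-1)d>0$. \qed

\subsection{Proof of Corollary \ref{corx}}
We first lift $(X,G)$, as in \cite{Xia13} for curves. Suppose that the pair has been lifted to $\bZ_q/p^r$. On each affine open subset, the scheme lifts to $\bZ_q/p^{r+1}$, and so does the $p$-divisible group \cite{Ill85}. By the proof of Lemma \ref{lem:lift}, any two lifts of the pair are isomorphic by a unique isomorphism reducing to the identity. Hence the local lifts glue.

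We obtain a smooth proper formal scheme with a versal $p$-divisible group. Its canonical bundle is ample modulo $p$. By Grothendieck's existence theorem, it is the completion of a smooth projective $\bZ_q$-scheme $\cX$. The bundles $\omega\subset\bD$, the connection and the Kodaira--Spencer isomorphism are algebraic as well. In particular we have a versal model, with $\cX^*=\cX$.

Choose an embedding $\bQ_q\subset\bC$. On $\cX_\bC$ the bundle $\bD$ has a connection, so its rational Chern classes vanish. Since the tangent bundle is $(\bD\otimes\omega^{-1})/\cO$, we get
\[
c(T_{\cX_\bC})=(1-c_1(\omega))^{n+1}.
\]
Thus $2(n+1)c_2=nc_1^2$. As the canonical bundle is ample, Yau's theorem \cite{Yau77} shows that $\cX_\bC$ is a ball quotient.

Comparing the total Chern class with that of $\bP^n$, the Riemann--Roch theorem gives $\chi(X,K_X)=c_1(\omega)^n$. The reduced scheme $X_n$ is cut out successively by $v_1,\dots,v_n$, so
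\[
\#\Sigma=c_1(\omega)^n\prod_{i=1}^n(p^i-1).
\]
The last assertion follows from Theorem \ref{main}. \qed

\end{document}
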